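# The exact Diophantine condition in the quantitative Oppenheim theorem for inhomogeneous forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which irrational inhomogeneous quadratic forms of signature (2,2) satisfy the quantitative Oppenheim asymptotic. The criterion is new for homogeneous forms too. In signature (2,1) the same condition is sufficient for arbitrary homogeneous part and shift. It is also necessary when the form is homogeneous or has rational homogeneous part. As applications we characterize the rectangular tori, and the Aharonov–Bohm fluxes on the square torus, with irrational parameters and Poisson pair correlation.

## 1. Introduction

Let $n\in\{3,4\}$. A *form* is a polynomial $P(x)=Q(x+\xi)$, where $Q$ is a real quadratic form of signature $(2,n-2)$ and $\xi\in\mathbb R^n$. Put $\|P-P'\|=\|Q-Q'\|+\|\xi-\xi'\|$. We call $P$ *rational* if $P-P(0)$ is proportional to a primitive integer polynomial. Its height $h(P)$ is then the largest absolute value of a coefficient of that polynomial.

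A *flat* is a set $A=x+L$, with $x\in\mathbb Z^n$ and $L$ a rational subspace, called its *direction*. Let $d(A)=d(L)$ be the covolume of $L\cap\mathbb Z^n$ in $L$. The flat is *exceptional* for $P$ if

* $\dim A=n-2$ and $P$ is constant on $A$, or
* $n=3$, $\dim A=2$, $-\xi\in A$, and $Q|_L$ is degenerate.

For $n=4$ this is the definition in [MM]. For $n=3$ it is not enough to exclude lines through $-\xi$. For example, if $Q=x_2^2-x_1x_3$ and $\xi=(\sqrt2,\sqrt3,0)$, then $P=3$ on the $x_1$-axis.

Fix a bounded star-shaped domain $\Omega$ with positive continuous radial function. For a bounded open interval $I$, let $\tilde N(I,T)$ count the $x\in\mathbb Z^n\cap T\Omega$ with $P(x)\in I$ that lie on no exceptional flat. The volume of $\{x\in T\Omega:P(x)\in I\}$ is asymptotic to $\lambda|I|T^{n-2}$, with $\lambda=\lambda_{Q,\Omega}$. The question is whether

$$\tilde N(I,T)\sim\lambda|I|T^{n-2}.\tag{1}$$

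### Previous results

In all other indefinite signatures with at least three variables, irrationality suffices [EMM1, MM]. In our two signatures it does not [EMM1]. Formula (1) was known for irrational $P$ in the following cases.

* **Signature (2,2), $\xi=0$,** when $Q$ is not extremely well approximable by split rational forms: Eskin–Margulis–Mozes [EMM2]. Kim and Oh [KO] recently gave a new proof under the same hypothesis.
* **Signature (2,2),** when $Q$ is as above or $\xi$ is Diophantine: Margulis–Mohammadi [MM, Theorem 1.9], extending Marklof [M].
* **Signature (2,1), $\xi=0$,** when $Q$ is not extremely well approximable by rational forms: Kim [K].
* **Signature (2,1),** when $Q$ is split rational and $\xi$ is Diophantine: [MM, Theorem 1.10], read with the exceptional set above.

Error terms in various cases are due to Strömbergsson–Vishe [SV], Lindenstrauss–Mohammadi–Wang [LMW] and Lindenstrauss–Mohammadi–Wang–Yang [LMWY].

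Each hypothesis in the list implies a polynomial bound $\|P-P'\|\gg h(P')^{-C}$ for split rational $P'$. Here *split* means that $Q'$ vanishes on a rational subspace of dimension $n-2$.

### New results

For rational $P'$, let $\nu_{P'}(X)$ be the number of directions $L$ of exceptional flats of $P'$ with $d(L)\le X$. Put

$$\kappa(P')=\lim_{X\to\infty}\nu_{P'}(X)/X .$$

The limit exists (Lemma 2), and it vanishes unless $P'$ is split. For irrational $P$ define

$$\varpi(P)=\limsup_{P'\to P,\ P'\text{ rational}}\ \kappa(P')\log\frac1{\|P-P'\|}\in[0,\infty].$$

A change of norms changes $\kappa$ and $\varpi$ by bounded factors.

**Theorem A.** *Let $P$ be irrational of signature (2,2).*

1. *Formula (1) holds for every $I$ if and only if $\varpi(P)=0$. If $\varpi(P)>0$, then for every $b>0$ it fails for $(-b,0)$ or for $(0,b)$.*
2. *$\tilde N(I,T)=O(T^2)$ for every $I$ if and only if $\varpi(P)<\infty$.*

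**Theorem B.** *Let $P$ be irrational of signature (2,1). If $\varpi(P)=0$, then (1) holds for every $I$. If $\varpi(P)<\infty$, then $\tilde N(I,T)=O(T)$ for every $I$. Both converses hold if $\xi\in\mathbb Z^3$ or if $Q$ is proportional to a rational form.*

We do not claim the converses for the remaining ternary forms.

Put $\tau=1/3$ for $n=4$ and $\tau=1/23$ for $n=3$. Lemma 3 shows that $\kappa(P')\ll h(P')^{-\tau}$, which gives the following.

**Corollary C.** *Formula (1) holds if $P$ is irrational and $\|P-P'\|\ge\exp(-o(h(P')^{\tau}))$ as $P'\to P$ through split rational forms.*

This contains all four cases listed above.

A sequence $(\lambda_j)$ of density $\rho$ has *Poisson pair correlation* if

$$T^{-1}\#\{(j,k):\lambda_j,\lambda_k<T,\ \lambda_j-\lambda_k\in I\}\to\rho^2|I|$$

for every bounded open interval $I\not\ni0$.

**Corollary D.**

(a) *Let $\sigma>0$ be irrational, with convergents $p_j/q_j$. The values $m_1^2+\sigma m_2^2$, $m\in\mathbb Z^2$, have Poisson pair correlation if and only if*

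$$\frac{\mathfrak g(p_jq_j)}{q_j}\log q_{j+1}\to0,\qquad\text{where}\quad \mathfrak g(N)=\prod_{\ell^a\parallel N}\Big(1+a\,\frac{\ell-1}{\ell+1}\Big).$$

(b) *Let $\beta\in\mathbb R^2\setminus\mathbb Q^2$. The values $|m+\beta|^2$, $m\in\mathbb Z^2$, have Poisson pair correlation if and only if*

$$\frac{\varphi(q)}{q^2}\log\frac1{\operatorname{dist}(q\beta,\mathbb Z^2)}\to0\qquad(q\to\infty).$$

### Method

The passage to spherical averages is that of [EMM1]. Reconstructing a rational form from five nearly null subspaces is an idea used in [K] and [KO]. Applying non-divergence to a dilated auxiliary lattice goes back to [EMM2, §10]. Our use of the second angle in §6 adapts [MM, §5].

The main new step is Proposition 6. It shows that at each time $T$ all significant escape of mass comes from a single rational form $P'$, and is at most a constant times $\kappa(P')$ per dyadic scale.

## 2. Notation and quoted results

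From now on $P$ is irrational, and implied constants may depend on it. We use the variable $y=x+\xi\in Y:=\mathbb Z^n+\xi$ and translate flats accordingly. We write $Q(\cdot,\cdot)$ for the bilinear form of $Q$.

Identify $\mathbb R^n$ with $M_2(\mathbb R)$ or $\mathrm{Sym}_2(\mathbb R)$ so that $Q=\pm\det$. Use a multiple of the Frobenius norm for which all $d(L)\ge1$.

The group $G=\mathrm{SL}_2(\mathbb R)^{n-2}$ acts by $y\mapsto g_1yg_2^t$ or $y\mapsto gyg^t$. Let $K=\mathrm{SO}(2)^{n-2}$, with Haar probability measure $dk$. Let $k_\theta$ be rotation by $\theta$, and let $b_T=\operatorname{diag}(T^{-1/2},T^{1/2})$. Put $a_T=(b_T,b_T)$ if $n=4$ and $a_T=b_T$ if $n=3$. When $n=4$, a single element of $\mathrm{SL}_2(\mathbb R)$ acts through the first factor.

For a flat $A=y+L$, let $w$ be the wedge of a basis of $L\cap\mathbb Z^n$. Put $z=w\wedge y$ and $\omega_A=(w,z)$. Then $gA$ has covolume $\|gw\|$ and distance $\|gz\|/\|gw\|$ from the origin.

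* If $n=4$, then $\bigwedge^3\mathbb R^4\cong\mathbb R^4$ and $\bigwedge^2\mathbb R^4=V_1\oplus V_2$. The $i$-th factor acts on $V_i\cong\mathrm{Sym}_2(\mathbb R)$ and the other factor acts trivially. For a plane write $w=w_1+w_2$. The Plücker relation gives $|\det w_1|=|\det w_2|$, and rank one elements of $V_i$ represent null planes.
* If $n=3$, then $\bigwedge^2\mathbb R^3\cong\mathrm{Sym}_2(\mathbb R)$. We put $w_1=w$ for both lines and planes.

For a lattice $\Delta$, let $\alpha_i(\Delta)$ be the reciprocal of the least covolume of a rank $i$ sublattice, and let $\alpha=\max_i\alpha_i$. We quote four results. None has a Diophantine hypothesis.

**(E1)** [EMM1, Theorem 3.2 and §5; see also MM, Theorem 4.2]. If $n=3$, then $\sup_{T\ge1}\int_K\alpha(a_Tk\mathbb Z^3)^{3/4}dk<\infty$. If $n=4$ and $i\in\{1,3\}$, then $\sup_{T\ge1}\int_K\alpha_i(a_Tk\mathbb Z^4)^{1.9}dk<\infty$.

**(E2)** [EMM2, Theorem 2.6; restated as MM, Theorem 4.5]. Let $n=4$ and fix $0<\mu<1$. Call a rational plane *quasinull* if $\|w_1\|\|w_2\|<\mu$. The set of $k$ such that $\|a_Tkw\|\le\delta$ for some non-quasinull plane has measure $O(\delta^{1.04})$, uniformly in $T\ge1$.

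**(KM)** [KM, §3 and Theorem 5.2]. In bounded dimension and degree there is $\gamma>0$ with the following properties, the constants being uniform. For a vector-valued trigonometric polynomial $f\ne0$ and an arc $J$,

$$|\{\theta\in J:\|f(\theta)\|\le\varepsilon\sup\nolimits_J\|f\|\}|\ll\varepsilon^\gamma|J|.\tag{2}$$

Let $M(\theta)$ be an invertible matrix of trigonometric polynomials, $\Delta$ a lattice and $0<\rho\le1$. Suppose $\max_\theta\operatorname{covol}(M(\theta)\Delta')\ge\rho$ for all nonzero sublattices $\Delta'$. Then the set of $\theta$ for which $M(\theta)\Delta$ has a nonzero vector shorter than $\varepsilon$ has measure $O((\varepsilon/\rho)^\gamma)$.

**(RS)** (Ratner [R], Shah [S]). In the space of affine lattices of the same covolume as $Y$, the closure of $GY$ is the orbit of a connected group containing the image of $G$. It carries an invariant probability measure $m$. For bounded continuous $\Phi$,

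$$\int_K\Phi(k,a_TkY)\,dk\to\iint\Phi\,dm\,dk .$$

We also use an elementary fact. In a fixed representation of $\mathrm{SL}_2(\mathbb R)$, for $R\ge1$,

$$\max_\theta\|b_Rk_\theta v\|\gg\begin{cases}\|v\|&\text{always},\\ R^{1/2}\|v\|&\text{if there is no nonzero fixed vector}.\end{cases}\tag{3}$$

Indeed, in an irreducible representation the top weight coordinate of $k_\theta v$ cannot vanish identically for $v\neq0$, and compactness gives (3).

## 3. Rational forms

**Lemma 1.** *Suppose a quadratic polynomial $F$ with nondegenerate quadratic part is constant on each of five $(n-2)$-dimensional flats with distinct directions. Then every polynomial of degree at most 2 that is constant on each of them has the form $cF+c'$.*

*The irrational form $P$ has finitely many exceptional directions, and its exceptional flats lie in finitely many linear hyperplanes of $y$-space.*

*Proof.* Projectively, the directions are five points of a smooth conic, or five lines of a smooth quadric surface. In the second case three lie in one ruling. In both cases they determine the quadratic part up to a scalar. They span $\mathbb R^n$, so a linear form constant on all five flats vanishes. This proves the first statement.

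Constancy on a flat is a rational linear condition, so five exceptional directions of dimension $n-2$ would make $P$ rational. For $n=3$, five exceptional planes would make the dual conic rational, and three of them would meet exactly in the point $x=-\xi$. Again $P$ would be rational.

Finally, an exceptional plane contains $y=0$, and an exceptional line of direction $v$ lies in $\{Q(v,y)=0\}$. ∎

**Lemma 2.** *For rational $P'$ of height $h$ and $X\ge1$,*

$$\nu_{P'}(X)=\kappa(P')X+O(h^{O(1)}X^{2/3}).$$

*Proof.* The possible directions form two families: the two rulings if $n=4$, and the null lines and degenerate planes if $n=3$. Both are empty unless $P'$ is split.

Suppose $P'$ is split. Cassels [C] showed that an isotropic integral form has a nonzero integral zero of size polynomial in its height. Applying this $n-2$ times gives a rational basis of height $\ll h^{O(1)}$ in which $Q'$ is a multiple of $\det$. So the Plücker vectors in each family are

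$$w=\frac{s^2w'+stw''+t^2w'''}{D(s,t)},\qquad \pm(s,t)\in\mathbb Z^2\text{ primitive}.$$

Here $w',w'',w'''$ are independent integer vectors of size $\ll h^{O(1)}$, and $D(s,t)$ is the gcd of the coordinates of the numerator. It divides every $3\times3$ minor of $(w',w'',w''')$.

A plane in these families is an exceptional direction exactly when $w\wedge\xi'$ is integral. A null line is an exceptional direction exactly when its $Q'$-orthogonal plane is. Hence $D(s,t)$ and exceptionality depend only on $(s,t)$ modulo an integer $\ll h^{O(1)}$.

In each residue class we count primitive vectors in the dilate by $\sqrt{DX}$ of $\{\|s^2w'+stw''+t^2w'''\|\le1\}$. This region has diameter $\ll h^{O(1)}$. Its boundary lies on a quartic curve, so it has length $\ll h^{O(1)}$. Lattice point counting and Möbius inversion give a constant times $X$, with error $O(h^{O(1)}X^{1/2}\log2X)$. ∎

**Lemma 3.** *For rational $P'$ near $P$, we have $\kappa(P')\ll h(P')^{-\tau}$.*

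*Proof.* We use the determinant method, in the style of Bombieri–Pila and Heath-Brown. Suppose $\kappa=\kappa(P')>0$. Identify $Q'$ with $\pm\det$ by a map of bounded distortion. In each family the Plücker vectors are then $\pm uu^t$ with $u\in\mathbb R^2$.

For large $X$, one family has at least $\kappa X/3$ exceptional directions with $|u|^2\ll X$. Five of these have their $u_i$ within an angle $O(1/(\kappa X))$. Writing $[u,u']=\det(u,u')$, we get

$$0<|[u_i,u_j]|\ll\kappa^{-1}\qquad(i\ne j).$$

Denote their Plücker vectors by $w^{(i)}$.

*Case $n=4$.* The covector $l_i=(x+\xi')\wedge w^{(i)}\in\bigwedge^3\mathbb R^4=(\mathbb R^4)^*$ is an affine function of $x$ with integer coefficients. So $(l_1\wedge l_2)(w^{(3)})$ is an integer polynomial.

After transposing if necessary, the planes are $u_i\otimes\mathbb R^2$. Let $[u,y]$ be the pair of determinants of $u$ with the columns of $y$. Then $l_i(u_3\otimes e)$ is a fixed multiple of $[u_i,u_3]\det([u_i,x+\xi'],e)$. Since $\det([u_1,y],[u_2,y])=\pm[u_1,u_2]\det y$,

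$$(l_1\wedge l_2)(w^{(3)})=c\,[u_1,u_2][u_1,u_3][u_2,u_3]\,P'(x),\qquad|c|\asymp1.$$

Hence $h(P')\ll\kappa^{-3}$.

*Case $n=3$.* The integer $q=|\det(w^{(1)},w^{(2)},w^{(3)})|$ is a Vandermonde determinant, so $0<q\ll\kappa^{-3}$.

Suppose the five directions are lines. The $6\times6$ determinant of the quadratic monomials in $w^{(1)},\dots,w^{(5)},x$ is an integer form $Q''(x)$. The decomposition $\mathrm{Sym}^2\mathbb R^3=\mathrm{Sym}^4\mathbb R^2\oplus\mathbb R$ shows that

$$Q''=c\prod_{i<j}[u_i,u_j]\cdot Q',\qquad |c|\asymp1.$$

Thus $\|Q''\|\ll\kappa^{-10}$. Exceptionality gives $2Q''(w^{(i)},\xi')\in\mathbb Z$. So $q(Q''(x+\xi')-Q''(\xi'))$ is integral, and $h(P')\ll\kappa^{-13}$.

If the directions are planes, the same construction gives an integer multiple of the dual form of size $\ll\kappa^{-10}$. Its adjugate has size $\ll\kappa^{-20}$, and $q\xi'$ is integral. So $h(P')\ll\kappa^{-23}$. ∎

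**Consequence.** Let $P'\to P$, put $\varepsilon=\|P-P'\|$, and suppose $\kappa(P')\log(1/\varepsilon)$ stays bounded away from zero. Then

$$h(P')\ll(\log1/\varepsilon)^{23}.\tag{4}$$

In particular $\varepsilon h(P')\to0$. Hence $P'$ eventually satisfies every homogeneous rational linear relation that holds among the nonconstant coefficients of $P$.

## 4. A closing lemma

Let $\mathcal P$ be the space of polynomials of degree at most 2, modulo constants. Let $\mathcal P_{\mathbb Z}$ be the lattice of those with integer coefficients in $x$. The group $G$ acts through the variable $y$, and $\mathcal P=\mathbb RQ\oplus W$. Here $W$ is $G$-invariant and has no nonzero vector fixed by the first $\mathrm{SL}_2$ factor. Write $F=c_FQ+F_W$.

For an affine subspace $A$, let $y_0$ be its point nearest the origin, and let $(e_i)$ be an orthonormal basis of its direction. Define its *defect* by

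$$\operatorname{def}A=\begin{cases}\max_{i,j}\{|Q(e_i,e_j)|,\ |Q(e_i,y_0)|\},&\dim A=n-2,\\ \max\{|\det(Q(e_i,e_j))|,\ \|y_0\|\},&n=3,\ \dim A=2.\end{cases}$$

The choice of basis affects this only by a bounded factor. A flat is exceptional for $P$ exactly when its defect is zero.

**Lemma 4.** *There is $C$ with the following property. Let $U$ be large, $0<\varepsilon\le U^{-C}$, and $g\in G$ with $\alpha_1(g\mathbb Z^n)\le U$. Call a flat $A$ tight if $gA$ has covolume at most $U$, distance at most $U$ from the origin, and defect at most $\varepsilon$.*

(a) *If five tight flats of equal dimension have distinct directions, then some nonzero $F\in\mathcal P_{\mathbb Z}$ satisfies $|c_F|\le U^C$ and $\|gF_W\|\le\varepsilon U^C$.*

(b) *Let $0\ne F\in\mathcal P_{\mathbb Z}$ satisfy $|c_F|\le U$ and $\|gF_W\|\le\varepsilon$. Then $F/c_F$ is, up to an additive constant, a rational form for which every tight flat is exceptional.*

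*Proof.* Call a quantity *moderate* if it is at most $U^{O(1)}$, and *tiny* if it is at most $\varepsilon U^{O(1)}$.

By Minkowski's second theorem, there are affine coordinates $t$ identifying $gY$ with $\mathbb Z^n$ such that the coordinate change and its inverse are moderate. In these coordinates $g\mathcal P_{\mathbb Z}$ consists of the integer polynomials. For tight $A$, the image $gA$ has a moderate integer base point and a moderate integer basis. The function $Q(y)$ becomes a polynomial $p(t)$ with moderate coefficients and moderate inverse Hessian.

We use the following fact about an integer matrix $M$ of bounded size with moderate entries. Its kernel is spanned by moderate integer vectors, and its nonzero singular values are at least $U^{-O(1)}$. So if $Mp$ is tiny, then $p$ is at tiny distance from $\ker M$.

(a) Suppose the flats have dimension $n-2$. Let $M$ express constancy on each of them. Then $Mp$ is tiny, so $\ker M$ contains a polynomial at tiny distance from $p$. Its quadratic part is nondegenerate. By Lemma 1, $\ker M$ is a line. Take $gF$ to be its primitive generator.

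Suppose instead that they are planes $v_i\cdot t=m_i$ in $\mathbb R^3$. The dual of the quadratic part of $p$ is tiny at each $v_i$. The same argument, with five points on a conic, gives a moderate nondegenerate integer form vanishing at the $v_i$, a multiple of which is at tiny distance from that dual. In particular $v_1,v_2,v_3$ are independent. The first three planes therefore meet in a rational point $t_1$ of moderate height, at tiny distance from the centre of $p$. Take $gF$ to be the adjugate form evaluated at $t-t_1$, with denominators cleared.

(b) Since $gF$ is a nonzero integer polynomial in $t$, we have $|c_F|\ge U^{-O(1)}$. So $gF/c_F-p$ is tiny, and the quadratic part of $F/c_F$ has the signature of $Q$.

Exceptionality of a tight flat of dimension $n-2$ means that the nonconstant coefficients of the restriction of $gF$ vanish. For a plane in $\mathbb R^3$, it means that a Gram determinant vanishes and that the centre of $gF$ satisfies the equation of the plane. All these quantities are tiny rational numbers with moderate denominators. They vanish if $C$ is large. ∎

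## 5. Thin flats

Let $T$ be large and $\delta>0$ small. If $n=3$, call every rational line and plane *admissible*. If $n=4$, call a rational plane admissible if it is quasinull and $\|w_1\|\ge\|w_2\|$. The constant $\mu$ is fixed small enough for the next proof.

For admissible $L$ put

$$\Theta(L)=\{\theta\in\mathbb R/\pi\mathbb Z:\|b_Tk_\theta w_1\|\le\delta\}.$$

Let $R\ge1$ be a power of 2. Divide $\mathbb R/\pi\mathbb Z$ into $R$ equal *arcs*, and put

$$B=\delta T/R,\qquad g_\theta=b_Rk_\theta .$$

Direct computation gives

$$\|g_\theta g_{\theta'}^{-1}\|\ll1+R|\theta-\theta'|.\tag{5}$$

**Lemma 5.** *Let $L$ range over the admissible subspaces with $R\le d(L)<2R$.*

(i) *$\Theta(L)$ is empty unless $B\gg1$. It has measure $O(\delta B^{-1/2}/R)$ and meets $O(1)$ arcs.*

(ii) *If $J$ is a union of $j$ arcs, then*

$$\Big|J\cap\bigcup_L\Theta(L)\Big|\ll\delta B^{-1/2}\frac jR+\delta^{3/2}B^{-3/8}.$$

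*Proof.* (i) For $\theta\in\Theta(L)$, the entries of $v=k_\theta w_1$ satisfy

$$v_{11}\ll\delta T,\qquad v_{12}\ll\delta,\qquad v_{22}\ll\delta/T.$$

So $|v_{11}|\asymp R$ and $B\gg1$. It also follows that $\|g_\theta w_1\|\ll1$ and $\det w_1\ll\delta^2$.

As a function of $\theta$, we have $v_{22}=c+c'\cos(2\theta-\theta_0)$ with $|c|+|c'|\asymp R$. Hence $|\Theta(L)|\ll(\delta/(TR))^{1/2}=\delta B^{-1/2}/R$.

If also $\theta+t\in\Theta(L)$, then $R\sin^2t\ll\delta|\sin t|+\delta/T$. So $|\sin t|\ll\delta/R$, and $\Theta(L)$ meets $O(1)$ arcs.

(ii) *Case $n=4$.* We have $\|w_2\|\ll\mu/R$. The Plücker relation and the spectral theorem give $w_1=\pm uu^t+O(\mu^2R^{-3})$, with $|u|^2\asymp R$. For two such planes, the integer $w\wedge w'\in\bigwedge^4\mathbb Z^4$ equals

$$\pm c\,[u,u']^2+O(\mu^2R^{-2}),$$

with $c>0$ fixed.

If $|[u,u']|$ is below a small constant, this integer vanishes, and so $[u,u']\ll\mu/R$. Then all $2\times2$ minors of the pair $w,w'\in\bigwedge^2\mathbb Z^4=\mathbb Z^6$ are $O(\mu)$. They vanish for small $\mu$, so the planes coincide.

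Thus distinct planes give lines $\mathbb Ru$ at angle $\gg1/R$. For $\theta\in\Theta(L)$, the bound on $v_{22}$ shows that $k_\theta u$ makes an angle $O(1/R)$ with the first axis. So each arc meets $O(1)$ of the sets $\Theta(L)$, and (i) finishes this case.

*Case $n=3$.* Fix $i=\dim L$, an arc, and a point $\theta$ in it. Suppose $\Theta(L)$ meets the arc. By (5), $g_\theta w$ is a primitive vector of $\Delta=g_\theta\bigwedge^i\mathbb Z^3$ in the set

$$\{\|v\|\ll1,\ |\det v|\ll\delta^2\}.$$

If these vectors span $\mathbb R^3$, there are $O(1)$ of them, because $\Delta$ has fixed covolume. Otherwise they lie in a $\Delta$-rational plane, whose covolume is $\gg1/\alpha$, where $\alpha=\alpha(g_\theta\mathbb Z^3)$.

The restriction of $\det$ to any plane has norm $\gg1$. Diagonalizing it shows that the vectors lie in two symmetric rectangles of size $O(1)\times O(\delta)$. A symmetric convex planar set contains $O(1+\text{area}/\text{covolume})$ primitive vectors. So there are $O(1+\delta\alpha)$ such $L$.

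Put $s=\delta B^{-1/2}$. By (i), the proportion of the arc covered is

$$\ll\min(1,s+s\delta\alpha)\le s+(s\delta\alpha)^{3/4}.$$

Integrate over $\theta\in J$ and use (E1). ∎

Call a flat $A$ with admissible direction $L$ *$\delta$-thin at $\theta$* if

* $n=3$ and $\|b_Tk_\theta\omega_A\|\le\delta$, or
* $n=4$, $\theta\in\Theta(L)$, and $\max_\phi\|a_T(k_\theta,k_\phi)\omega_A\|\le\delta^{0.9}$.

Let $A$ be $\delta$-thin at $\theta$ and let $g\in\mathrm{SL}_2(\mathbb R)$. We record bounds for the defect of $gA$.

If $n=4$, apply (3) to the second factor. This gives

$$\|w_2\|\ll\delta^{0.9},\qquad\|b_Sk_\theta z\|\le T^{1/2}\|b_Tk_\theta z\|\ll\delta^{0.9}\quad(1\le S\le T).\tag{6}$$

By the Plücker relation, the direction of $gA$ is within $O(\|w_2\|/\|gw\|)$ of a null plane. Hence

$$\operatorname{def}(gA)\ll(\|w_2\|+\|gz\|)/\|gw\|.\tag{7}$$

If $n=3$, we use invariants of $G$. We have $\det w\ll\delta^2$. For a plane, $z$ is an invariant scalar of size $O(\delta)$. For a line and any $y\in A$, the quantity $Q(w)Q(y)-Q(w,y)^2$ is a fixed multiple of $\det z\ll\delta^2$. Hence

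$$\operatorname{def}(gA)\ll\delta\,(1+\|gw\|^{-1})^2\,(1+\operatorname{dist}(0,gA)).\tag{8}$$

Call a rational form $P'$ *$T$-close* if $h(P')\le T^{1/10}$ and $\|P-P'\|\le T^{-1/2}$. For large $T$, any two $T$-close forms are proportional, since the $2\times2$ minors of their primitive coefficient vectors are $O(T^{1/5-1/2})$. Put $\kappa_T=\kappa(P')$ if a $T$-close form exists, and $\kappa_T=0$ otherwise. Then

$$\limsup_{T\to\infty}\kappa_T\log T\le2\varpi(P).\tag{9}$$

**Proposition 6.** *There is $\eta>0$ such that the following holds for all small $\delta$ and large $R$. The set of $\theta$ at which some flat with $R\le d(A)<2R$ is $\delta$-thin has measure*

$$\ll\delta B^{-1/4}(\delta^\eta+R^{-\eta}+\kappa_T).$$

*Proof.* We treat each dimension of $A$ separately, and we may assume $B\gg1$. Put $E=\min(1/\delta,R)^{4\eta}$. The exponents $O(1)$ and $C_i$ below do not depend on $\eta$, which is chosen small in terms of them. If $B\ge E$, Lemma 5(ii) with $j=R$ suffices. So assume $B<E$.

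*Step 1: good arcs.* Call an arc *good* if $\alpha_1(g_\theta\mathbb Z^n)\le E^{1/\gamma}$ throughout it. By (KM), (3) and (5), only $O(R/E)$ arcs are not good. Lemma 5(ii) bounds their contribution as required.

Call a good arc *occupied* if one of our flats is thin at some point of it. If at most $R/E$ arcs are occupied, Lemma 5(ii) again suffices. Assume that more are.

Suppose $A$ is thin at $\theta'$, $\theta$ lies in a good arc, and $|\theta-\theta'|\ll E/R$. We claim that

$$\|g_\theta w\|\le E^{O(1)},\qquad \operatorname{dist}(0,g_\theta A)\le E^{O(1)},\qquad\operatorname{def}(g_\theta A)\le\delta^{0.9}E^{O(1)}.\tag{10}$$

The element $b_Rb_T^{-1}$ has norm $T/R$ on $\mathrm{Sym}_2(\mathbb R)$. Together with (6) when $n=4$, this gives $\|g_{\theta'}\omega_A\|\ll B<E$. Passing from $\theta'$ to $\theta$ costs a factor $E^{O(1)}$, by (5). Goodness gives $\|g_\theta w\|\ge E^{-O(1)}$. Now (6)–(8) give (10).

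*Step 2: local rational approximations.* Group consecutive arcs into blocks of $\lceil C_0E\rceil$, the last block possibly shorter. By Lemma 5(i), a block whose thin flats have at most four directions contains $O(1)$ occupied arcs. For large $C_0$, such blocks contain at most $R/(2E)$ occupied arcs in total.

On each remaining occupied arc, five flats with distinct directions satisfy (10). By Lemma 4(a), for every $\theta$ in a set of measure $\gg1/E$ there is a nonzero $F\in\mathcal P_{\mathbb Z}$ with

$$|c_F|\le E^{C_1},\qquad\|g_\theta F_W\|\le\delta^{0.9}E^{C_1}.$$

*Step 3: one global approximation.* Put $C_2=C_1+2/\gamma$. Let $\mathcal D$ multiply $\mathbb RQ$ by $E^{-C_2}$ and $W$ by $\delta^{-0.9}E^{-C_2}$.

The lattice $\mathcal Dg_\theta\mathcal P_{\mathbb Z}$ has a nonzero vector of length $O(E^{-2/\gamma})$ on a set of measure $\gg1/E$. If the hypothesis of (KM) held with $\rho=1$, this set would have measure $O(E^{-2})$. Since $E$ is large, some nonzero sublattice $\Delta'$ must have $\operatorname{covol}(\mathcal Dg_\theta\Delta')<1$ for all $\theta$.

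If $\Delta'$ had rank $i\ge2$, then (3) would give

$$\max_\theta\operatorname{covol}(\mathcal Dg_\theta\Delta')\gg E^{-iC_2}\delta^{-0.9(i-1)},$$

which is large. So $\Delta'=\mathbb ZF$, where

$$|c_F|\le E^{C_2},\qquad\max_\theta\|g_\theta F_W\|\le\delta^{0.9}E^{C_2}.\tag{11}$$

By (3) again,

$$\|F_W\|\ll\delta^{0.9}E^{C_2}R^{-1/2}=\delta^{0.4}E^{C_2}(B/T)^{1/2}\le\delta^{0.3}T^{-1/2}.$$

Since $F$ is a nonzero lattice vector, $|c_F|\gg1$. So $F/c_F$ defines a rational form $P'$ with $\|P-P'\|\le T^{-1/2}$ and $h(P')\ll R^{4\eta C_2}$. As $R\ll\delta T$, the form $P'$ is $T$-close.

*Step 4: counting.* Apply Lemma 4(b), using (11) and (10) with $\theta=\theta'$. Every one of our flats that is thin at a point of a good arc is exceptional for $P'$. By Lemma 2, these flats have $O(\kappa_TR+R^{5/6})$ directions. Lemma 5(i) completes the proof. ∎

## 6. Escape of mass

Fix $r\ge1$. Let $Z_T(k)$ be the number of $y\in Y$ with $\|a_Tky\|\le r$. Let $\tilde Z_T(k)$ count those that lie on no exceptional flat of $P$.

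**Proposition 7.**

$$\lim_{M\to\infty}\limsup_{T\to\infty}\int_{\{Z_T>M\}}\tilde Z_T\,dk\ll_r\varpi(P).$$

*Proof.* Suppose $Z_T(k)>M$ and $\tilde Z_T(k)>0$. Let $L$ be spanned by the $v\in\mathbb Z^n$ with $\|a_Tkv\|\le2r$. All the counted points lie on one flat $A(k)$ of direction $L$, and this flat is not exceptional.

By Minkowski's second theorem,

$$Z_T(k)\ll\|a_Tkw\|^{-1}\ll\|a_Tk\omega_{A(k)}\|^{-1}.$$

For large $M$ we have $0<\dim L<n$. For $\delta$ a power of 2, let $\mathcal E_\delta$ be the set of these $k$ with $\delta/2<\|a_Tk\omega_{A(k)}\|\le\delta$. The integral is

$$\ll\sum_{\delta\ll1/M}\delta^{-1}|\mathcal E_\delta|.\tag{12}$$

*Reduction to thin flats.* If $n=3$ and $k_\theta\in\mathcal E_\delta$, then $A(k_\theta)$ is already $\delta$-thin at $\theta$.

Let $n=4$. Delete from $\mathcal E_\delta$ the $k$ for which $\alpha_1$ or $\alpha_3$ of $a_Tk\mathbb Z^4$ exceeds $\delta^{-0.6}$. By (E1) these have measure $O(\delta^{1.14})$. For the other $k$, the flat $A(k)$ is a plane. By (E2), deleting a further set of measure $O(\delta^{1.04})$ makes its direction quasinull. By the symmetry of the two factors, it suffices to treat the set $\mathcal E'_\delta$ of remaining $k$ whose direction is admissible.

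For $k\in\mathcal E'_\delta$, every two-dimensional flat $A'\ne A(k)$ satisfies

$$\|a_Tk\omega_{A'}\|\gg\delta^{0.6}.\tag{13}$$

If $A'$ is parallel to $A(k)$, then $z'-z$ is a nonzero element of $\bigwedge^3\mathbb Z^4$, and the bound on $\alpha_3$ applies. Otherwise a reduced basis of the direction lattice of $a_TkA'$ has one vector longer than $2r$, and the other has length at least $\delta^{0.6}$.

Fix $\theta$. For each two-dimensional flat $A$ put $f_A(\phi)=\|a_T(k_\theta,k_\phi)\omega_A\|$. Call $\phi$ a *marked point of $A$* if $k=(k_\theta,k_\phi)\in\mathcal E'_\delta$, $A(k)=A$, and $\max f_A>\delta^{0.9}$. Consider, for all $A$, the components $J$ of $\{f_A<\delta^{0.9}\}$ that contain a marked point of $A$.

Each $J$ is a proper subinterval of the circle with $\sup_Jf_A=\delta^{0.9}$. By (2), its marked points have measure $O(\delta^{\gamma/10}|J|)$.

By (13), a marked point in $J$ lies in no other interval of the collection. Among three intervals with a common point, one is contained in the union of the other two. So no point lies in three of our intervals. The marked points therefore have total measure $O(\delta^{\gamma/10})$.

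Summing Lemma 5(ii) over $R$ shows that the projection of $\mathcal E'_\delta$ to $\theta$ has measure $O(\delta)$. So outside a subset of $\mathcal E'_\delta$ of measure $O(\delta^{1+\gamma/10})$, the flat $A(k)$ is $\delta$-thin at $\theta$. All the deleted sets together contribute $O(M^{-c})$ to (12), for some $c>0$.

In both dimensions it remains to bound

$$\sum_{\delta\ll1/M}\ \sum_R\ \delta^{-1}\big|\{\theta:\text{some non-exceptional }A\text{ with }R\le d(A)<2R\text{ is }\delta\text{-thin at }\theta\}\big|.$$

Only terms with $B=\delta T/R\gg1$ occur. Fix a large $R_0$.

*Terms with $R\ge R_0$.* The sum of $B^{-1/4}$ over either dyadic variable, with the other fixed, is $O(1)$. There are $O(\log T)$ values of $R$. By Proposition 6 these terms total

$$O(M^{-\eta}+R_0^{-\eta}+\kappa_T\log T).$$

*Terms with $R<R_0$ and $\delta>R_0^2/T$.* By Lemma 5(ii) these total $\ll\sum B^{-3/8}\ll R_0^{-3/8}$.

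*Terms with $R<R_0$ and $\delta\le R_0^2/T$.* Here a thin flat has $\|\omega_A\|\ll R_0^2$. For $n=3$ this holds because $\|\omega_A\|\le\delta T$, and for $n=4$ it follows from (6). So $A$ belongs to a finite set independent of $T$.

By (6)–(8) with $g=1$, its defect is $O_{R_0}(T^{-0.9})$. For large $T$ the defect must be zero, so $A$ is exceptional. These terms therefore vanish.

Let $T\to\infty$, then $M\to\infty$, then $R_0\to\infty$, and use (9). ∎

## 7. Sufficiency

Normalize Lebesgue measure so that $\mathbb Z^n$ has covolume 1. For $0\le f\in C_c(K\times(\mathbb R^n\setminus0))$ put $\Phi_T(k)=\sum_{y\in Y}f(k,a_Tky)$. We first show that

$$\lim_{M\to\infty}\lim_{T\to\infty}\int_K\min(\Phi_T,M)\,dk=\iint f\,dv\,dk.\tag{14}$$

The quotient of $\mathfrak{sl}_n\oplus\mathbb R^n$ by $\operatorname{Lie}G$ is a sum of two non-isomorphic irreducible modules. So the group in (RS) is the image of $G$, or is $\mathrm{SL}_n(\mathbb R)$, or contains all translations.

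In the first case the stabilizer of $Y$ is a lattice in $G$ preserving $\mathcal P_{\mathbb Z}$. By Borel density its fixed space in $\mathcal P$ is $\mathbb RQ$, so $P$ would be rational.

In the other two cases, the $m$-average of the counting measure is Lebesgue measure on $\mathbb R^n\setminus0$. With translations this follows from Fubini's theorem. For $\mathrm{SL}_n(\mathbb R)$ the average is invariant, hence a multiple of Lebesgue measure. The multiple is 1, by counting in large balls and dominating by the integrable function $\alpha$.

Now (RS) and monotone convergence give (14).

Next we recall the kernel argument of [EMM1, §3]. Let $e=\operatorname{diag}(1,0)$, and let $\chi\ge0$ be a nonzero continuous bump function of the $n-2$ off-diagonal coordinates. Given $0\le\psi\in C_c((\mathbb R^n\setminus0)\times\mathbb R)$, take

$$f(k,v)=\psi(v_{11}k^{-1}e,\,Q(v))\,|v_{11}|^{n-2}\chi(v).$$

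This function has compact support. If $v=a_Tky$ and $f(k,v)\ne0$, then

$$y/T=v_{11}k^{-1}e+O(1/T),\qquad|v_{11}|\asymp1.\tag{15}$$

Such a $y$ is $K$-equivalent to $\operatorname{diag}(s,s')$ with $|s|\asymp T$ and $s'\ll1/T$. After rotation by $(\theta,\phi)$, the off-diagonal entries are $s\cos\theta\sin\phi$ and $s\sin\theta\cos\phi$, up to $O(1/T)$. Here $\phi=\theta$ if $n=3$. So, after normalizing $\chi$,

$$T^{n-2}\int_Kf(k,a_Tky)\,dk=\psi(y/T,Q(y))+o(1)\tag{16}$$

uniformly in $y$. The left side vanishes unless $(y/T,Q(y))$ is within $O(1/T)$ of $\operatorname{supp}\psi$. Integrating over $y$ gives

$$\iint f=\lim_{T\to\infty} T^{2-n}\int\psi(y/T,Q(y))\,dy.$$

**Lemma 8.** *Let $S_T$ lie within bounded distance of a union of $O(T^{1/4})$ linear hyperplanes. Then at least $(\lambda|I|-o(1))T^{n-2}$ points $x\in\mathbb Z^n\cap T\Omega$ satisfy $P(x)\in I$ and $x+\xi\notin S_T$.*

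*Proof.* Take $\psi\le1$ supported in $(\Omega\setminus0)\times I$. If a point of $S_T$ contributes to $\Phi_T(k)$, then by (15), $k^{-1}e$ is within $O(1/T)$ of one of the hyperplanes.

For each hyperplane this is a condition $|u^tMu'|\ll1/T$ on unit vectors $u,u'\in\mathbb R^2$, with $\|M\|=1$. When $n=3$, $M$ is symmetric and $u=u'$. The condition holds on a set of measure $O(T^{-1/2})$.

Removing $S_T$ therefore changes $\Phi_T$ only on a set of measure $O(T^{-1/4})$, so (14) is unaffected. Apply (16) and let $\psi$ increase to the indicator function. ∎

By Lemma 1, we may take $S_T$ to be the exceptional set. So $\liminf T^{2-n}\tilde N(I,T)\ge\lambda|I|$ for every irrational $P$.

For the upper bound, take $\psi=1$ near the closure of $(\Omega\setminus\frac12\Omega)\times I$. Let $\tilde\Phi_T$ be the sum over non-exceptional points. For suitable $r$,

$$\tilde\Phi_T\le\min(\Phi_T,M\|f\|_\infty)+\|f\|_\infty\tilde Z_T\mathbf 1_{\{Z_T>M\}}.$$

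By (14), (16) and Proposition 7, the count in the shell $T\Omega\setminus\frac T2\Omega$ is at most

$$\Big(\iint f+O_f(\varpi(P))+o(1)\Big)T^{n-2}.$$

If $\varpi(P)<\infty$, summing over the shells at scales $T/2^j$ gives $\tilde N(I,T)=O(T^{n-2})$. If $\varpi(P)=0$, first let $\psi$ decrease to the indicator function, and then sum. This gives (1), and proves sufficiency in Theorems A and B.

## 8. Necessity

Let $0<c<\varpi(P)$. Choose rational forms $P'\to P$ with $\kappa(P')\log(1/\varepsilon)\ge c$, where $\varepsilon=\|P-P'\|$. Put $T=\varepsilon^{-1/3}$. Then $P-P'=o(1)$ on $T\Omega$, and $h(P')=T^{o(1)}$ by (4).

Let $\mathcal L$ be the set of exceptional directions of $P'$ with $T^{1/8}<d(L)\le T^{1/4}$. Lemmas 2 and 3 and partial summation give

$$\#\mathcal L\ll T^{1/4},\qquad\sum_{L\in\mathcal L}\frac1{d(L)}=\frac{\kappa(P')\log T}8+o(1)\ge\frac c{24}+o(1).\tag{17}$$

We now work in the variable $x$. Implied constants do not depend on $c$.

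**Signature (2,2).** The exceptional plane of $P'$ with direction $L\in\mathcal L$ passes through $-\xi'$, and $P'$ vanishes on it. It has a lattice basis of length $O(T^{1/4})$, so it contains $\gg T^2/d(L)$ integer points of $T\Omega$.

For large $T$ this plane is not exceptional for $P$, by Lemma 1. So $P$ restricts to a nonzero polynomial on it, and vanishes at only $O(T)$ of these points. A point other than $-\xi'$ lies on at most two such planes.

By (17), for any $b>0$ we obtain $\gg cT^2$ points with $0<|P(x)|<b$. They are non-exceptional, because $P$ vanishes on its exceptional planes.

Apply Lemma 8, with $S_T$ consisting of these planes and the exceptional set of $P$. Along our sequence of $T$,

$$\tilde N((-b,0),T)+\tilde N((0,b),T)\ge(2b\lambda+c_1c-o(1))T^2,$$

with $c_1>0$ independent of $c$. If $\varpi(P)=\infty$, then $c$ can be taken arbitrarily large. This completes the proof of Theorem A.

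**Signature (2,1).** For $L\in\mathcal L$, let $\ell$ be the null line of $Q'$ in $L$, and let $\ell^\perp$ be its $Q'$-orthogonal plane. We claim that the exceptional plane $-\xi'+\ell^\perp$ contains $\gg T/d(L)$ integer points of $T\Omega$ within bounded distance of $-\xi'+\ell$.

* Suppose $\xi\in\mathbb Z^3$. The remark after (4) gives $\xi'=\xi$. If $L$ is a line, use the points of $-\xi+L$. If $L$ is a plane, use a rectangle of size $\asymp T\times1$ along $\ell$, centred at the lattice point $-\xi$. By Blichfeldt's pigeonhole argument it contains $\gg T/d(L)$ lattice points.
* Suppose $Q$ is proportional to a rational form. The same remark shows that $Q'$ is proportional to $Q$, so $d(\ell^\perp)\asymp d(\ell)$. The lattice lines parallel to $\ell$ in the plane have spacing $d(\ell^\perp)/d(\ell)\asymp1$. Use the one nearest to $-\xi'$.

On these points $P'$ is bounded, so $|P|<b$ for some $b$ independent of $c$. A point other than $-\xi'$ lies on at most two of the tangent planes.

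It remains to discard the points that are exceptional for $P$. Those with $|P|<b$ lie in finitely many planes tangent to the cone of $P$, and hence within bounded distance of finitely many fixed lines.

For $L\in\mathcal L$ of a given dimension, the lines $\ell$ are at mutual angles $\gg T^{-1/2}$, because $d(L)\le T^{1/4}$. So for all but $O(1)$ of the $L$, only $O(T^{1/2})$ of the chosen points are exceptional. Omitting those $O(1)$ directions changes the sum in (17) by $o(1)$.

Lemma 8 now gives $\tilde N((-b,b),T)\ge(2b\lambda+c_1c-o(1))T$ along the sequence. This completes the proof of Theorem B. ∎

## 9. Proof of Corollary D

Apply Theorem A to the difference of two copies of the binary polynomial, with $\Omega$ a product of two ellipses. The shift changes the dilation parameter only by $O(1)$. Exceptional planes contribute only the value 0. So the pair correlation is Poisson exactly when $\varpi(P)=0$.

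By the remark after (4), only approximants of the same shape as $P$ matter.

**(a)** The approximants are multiples of $q(x_1^2-x_3^2)+p(x_2^2-x_4^2)$, with $\gcd(p,q)=1$. The best multiple is at distance $\asymp|\sigma-p/q|$ from $P$.

A fixed rational substitution changes $\kappa$ by a bounded factor, so we may use $qx_1x_2-px_3x_4$. One ruling consists of the planes

$$tqx_1=sx_4,\qquad tpx_3=sx_2,\qquad\gcd(s,t)=1,$$

and the other is symmetric. The covolume of this plane is

$$\frac{\sqrt{(s^2+q^2t^2)(s^2+p^2t^2)}}{\gcd(s,pq)}\asymp\frac{s^2+q^2t^2}{\gcd(s,pq)}.$$

So $\kappa$ is comparable to $1/q$ times the mean of $\gcd(s,pq)$ over primitive $(s,t)$. For a prime $\ell$, the condition $\ell^j\mid s$ has density $1/(\ell^{j-1}(\ell+1))$ among primitive vectors. The mean is therefore $\mathfrak g(pq)$, and $\kappa\asymp\mathfrak g(pq)/q$.

Fractions that are not convergents satisfy $|\sigma-p/q|\ge1/(2q^2)$, so they contribute nothing to $\varpi$. For convergents, $\log(1/|\sigma-p_j/q_j|)\asymp\log q_{j+1}$. This proves (a).

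**(b)** Write $Q=|z_1|^2-|z_2|^2$ on $\mathbb C^2$. The approximants have shift $(\beta',\beta')$, where $\beta'=(a_1+ia_2)/q$ and $\gcd(a_1,a_2,q)=1$.

The rational null planes are $\bar uz_2=uz_1$ and $\bar uz_2=u\bar z_1$, with $u=s+it$ and $\gcd(s,t)=1$. They have covolume $\asymp|u|^2$. They are exceptional directions exactly when, respectively,

$$2it\beta'\in(u,\bar u)\qquad\text{or}\qquad2i(sa_2-ta_1)/q\in(u,\bar u).$$

The ideal $(u,\bar u)\subset\mathbb Z[i]$ contains 2. So the first condition holds if $q\mid t$, and only if $q\mid2t$. The second behaves in the same way with $sa_2-ta_1$ in place of $t$. Hence

$$\kappa\asymp\frac1q\prod_{\ell\mid q}\Big(1+\frac1\ell\Big)^{-1}\asymp\frac{\varphi(q)}{q^2}.$$

Finally, $\varphi(q)q^{-2}\log q\to0$, and $\varphi(q)/q^2$ decreases when $q$ is replaced by a multiple. So the condition $\varpi(P)=0$ is equivalent to the stated limit. ∎
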